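\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand{\Cl}{\mathbb{C}}
\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\te}{\theta}
\newcommand{\bte}{\boldsymbol{\theta}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Hardy}{\mathbb{H}^2}
\newcommand{\zd}{z^\dagger}
\newcommand{\zpd}{z'^{\dagger}}
\newcommand{\Ah}{\hat{A}}
\newcommand{\Bh}{\hat{B}}
\DeclareMathOperator{\dom}{dom}
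\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\labelenumi}{{\em\roman{enumi})}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Localization in Integrable Models with a Bound State}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a factorizing S-matrix for one species of massive particles with a bound state pole in the physical strip, such as that of the Bullough--Dodd model, we construct a Poincar\'e covariant net of von Neumann algebras on two-dimensional Minkowski space. The wedge algebras are generated by semibounded selfadjoint versions of the fields of Cadamuro and Tanimoto. The strong commutativity of these fields was an open problem, which we solve by a quadratic form argument.

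For regular S-matrices, the vacuum is cyclic for the algebras of all sufficiently large double cones, the theory is asymptotically complete, and its S-matrix is the prescribed one. We also determine all Longo--Witten endomorphisms of these models. They are the second quantizations of those symmetric inner functions which solve the bootstrap equation.
\end{abstract}

\section{Introduction}

A relativistic quantum theory can be specified by saying which observables are measurable in which region $O$ of spacetime, that is, by a net of von Neumann algebras $\A(O)$ \cite{Haag,Araki}. In two dimensions, such a net can be obtained from a single algebra $\M$, attached to a wedge, by translating it and forming relative commutants \cite{Bor92}. A construction along these lines has two parts: one has to find $\M$, and one has to show that the relative commutants are large.

For many integrable models both parts have been carried out, with the two-particle S-matrix as the only input \cite{Sch97,Lec03,BL04,Lec08,AL17}. For one species of particles this input is a scattering function $S$, a certain inner function on the physical strip $0<\im\zeta<\pi$. Inner functions also describe the endomorphisms of standard pairs \cite{LW11}. Lechner and Longo \cite{LL15} used them to build nets of standard subspaces, studied the minimal localization length of these nets, and asked for a better understanding of the relation between endomorphisms and scattering functions.

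An inner function has no poles, and so these constructions exclude bound states. This is a serious restriction, since bound states are a typical feature of integrable models. The basic example is the Bullough--Dodd model, whose single particle is a bound state of two copies of itself \cite{AFZ79}. Its S-matrix and many of its form factors \cite{FMS93} have long been known. But already the first part of the construction breaks down for it, because the poles of $S$ spoil the commutation between the fields of opposite wedges.

Cadamuro and Tanimoto \cite{CT15,CT17} found that the residues can be cancelled by adding a ``bound state operator'' $\chi$ to the field. The corrected fields commute weakly on a dense domain. However, $\chi$ is an analytic difference operator in an arbitrary number of variables, and this domain is not invariant. Whether the fields have strongly commuting selfadjoint extensions, as is needed to obtain von Neumann algebras, was left open. Tanimoto \cite{Tan15,Tan16} singled out test functions for which $\chi$ is positive. Under additional assumptions on $S$, he reduced strong commutativity to the essential selfadjointness of the sum of two bound state operators, and proved the latter for at most two particles. To our knowledge, this is where the problem has remained.

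In this article we solve it, and complete the construction. The idea is to avoid operator domains altogether. If $z(\te)$ is the Zamolodchikov--Faddeev annihilation operator, then for suitable functions $w,\alpha$ the field of Cadamuro and Tanimoto is a square up to a constant,
\begin{align}\label{eq:Intro}
 G=\int d\te\,\Ah(\te)^*\Ah(\te)-\|\alpha\|^2\,,\qquad
 \Ah(\te)=w(\te-\tfrac{i\pi}{6})\,z(\te-\tfrac{i\pi}{6})+\alpha(\te)\,.
\end{align}
It therefore has a canonical selfadjoint realization. The operator $\Ah$ and its mirror image $\Bh$ commute, and the commutator of $\Ah^*$ and $\Bh$ is bounded. We deduce from this that the resolvent of $G$ preserves the form domain of the mirror field. Strong commutativity then becomes an identity between quadratic forms, which follows from the bootstrap equation, for all particle numbers at once.

The class of S-matrices is introduced in Section~\ref{Section:S}. It consists of all scalar solutions of the unitarity, crossing and bootstrap equations that have the bound state pole, with a residue of the physical sign, and are otherwise bounded in the physical strip. Strong commutativity is proven in Section~\ref{Section:Commutation}. In Section~\ref{Section:Wedge} we obtain the wedge algebra, compute its modular data, and show that an endomorphism of the one-particle standard pair lifts to it if and only if the corresponding inner function solves the bootstrap equation. Section~\ref{Section:Local} contains the main result, Theorem~\ref{Theorem:Main}: {\em every regular S-matrix in our class, in particular that of the Bullough--Dodd model, is the S-matrix of an asymptotically complete local net.} As in \cite{AL17} for models without bound states, local observables are obtained in all double cones above a certain size. We comment on this point and on other open questions in Section~\ref{Section:Conclusions}. Two technical lemmas are proven in Appendix~\ref{Section:Appendix}.

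\section{Scattering functions with a bound state and their Fock spaces}\label{Section:S}

We use the spacetime conventions of \cite{LL15}. Thus $x_\pm=x_0\pm x_1$, the right wedge is $W=\{x_+>0,\,x_-<0\}$, and on the one-particle space $\Hil_1=L^2(\Rl,d\te)$ of mass $m>0$, the translation by $x$ multiplies with
\begin{align*}
 e_x(\te):=\exp\left(\tfrac{im}{2}(x_+e^\te+x_-e^{-\te})\right).
\end{align*}
With this parametrization, $\te$ corresponds to the velocity $-\tanh\te$. Scalar products are linear in the right entry, and $\bar F(\zeta):=\overline{F(\bar\zeta)}$ for an analytic function $F$. Almost all complex shifts that occur below are multiples of
\begin{align*}
 \delta:=\frac{i\pi}{6}\,.
\end{align*}
We write $\Hardy(a,b)$ for the Hardy space of the strip $a<\im\zeta<b$, with values in $\Cl$ or in a Hilbert space, and $D:=i\,d/d\te$. Recall that $\psi\in\dom e^{\la D}$ if and only if $\psi$ is the boundary value of a Hardy function on the strip between $\Rl$ and $\Rl+i\la$, and that then $e^{\la D}\psi=\psi(\,\cdot+i\la)$.

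\begin{definition}\label{Definition:S}
 A scattering function with a bound state is a meromorphic function $S$ on $\Cl$ with the following properties.
 \begin{enumerate}
  \item Unitarity and crossing: $\overline{S(\te)}=S(\te)^{-1}=S(-\te)=S(\te+i\pi)$ for $\te\in\Rl$.
  \item Bootstrap equation: $S(\zeta+2\delta)=S(\zeta)\,S(\zeta+4\delta)$.
  \item In the strip $0\leq\im\zeta\leq\pi$, the function $S$ has simple poles at $2\delta$ and $4\delta$ and is bounded outside neighbourhoods of these two points. There is $g>0$ such that
  \begin{align}\label{eq:Residue}
   \Res_{4\delta}S=\frac{ig^2}{2\pi}\,.
  \end{align}
 \end{enumerate}
 We call $S$ regular if it is bounded on $|\im\zeta|\leq\kappa$ for some $\kappa>0$.
\end{definition}

This is essentially the setting of \cite{CT15}. The position of the poles is dictated by kinematics: two particles with rapidities $\te\pm2\delta$ have the momentum of one particle with rapidity $\te$. By crossing, the residue at $2\delta$ is $-ig^2/2\pi$.

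\begin{example}\label{Example:BD}
 Let $s_a(\zeta):=\dfrac{\sinh\zeta+i\sin\pi a}{\sinh\zeta-i\sin\pi a}$. The S-matrix of the Bullough--Dodd model,
 \begin{align*}
  S=s_{2/3}\,s_{-b/3}\,s_{(b-2)/3}\,,\qquad 0<b<1\,,
 \end{align*}
 is a regular scattering function with a bound state.
\end{example}

Indeed, the bootstrap equation follows from $s_a(\zeta+2\delta)s_a(\zeta-2\delta)=s_{a+1/3}(\zeta)s_{a-1/3}(\zeta)$, $s_{-a}=1/s_a$ and $s_{1-a}=s_a$. At $4\delta$, the first factor has residue $-2\sqrt3\,i$, the second is positive and the third is negative.

The sign of the residue has a consequence that will make our estimates uniform in the particle number.

\begin{lemma}\label{Lemma:Contraction}
 Let $S$ be a scattering function with a bound state. Then $S(0)=-1$, and $|S(\zeta)|\leq1$ for $0\leq\im\zeta\leq\frac\pi6$.
\end{lemma}
\begin{proof}
 The first claim follows by letting $\zeta\to0$ in $S(\zeta)=S(\zeta+2\delta)/S(\zeta+4\delta)$. Next, unitarity, crossing and the bootstrap equation give
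 \begin{align}\label{eq:Centre}
  S(\te+3\delta)=S(\te+\delta)S(\te+5\delta)=|S(\te+\delta)|^2\,,\qquad\te\in\Rl\,.
 \end{align}
 On the imaginary axis $S$ is real. We have $S(3\delta)\geq0$, and $S(i\la)\to-\infty$ for $\la\nearrow\frac{2\pi}3$ by \eqref{eq:Residue}. Hence $S(i\pi a)=0$ for some $a\in[\frac12,\frac23)$. By crossing, $i\pi(1-a)$ is a zero as well, and the zero has even order if $a=\frac12$. Thus $S/(s_{2/3}s_{-a})$ is bounded and analytic in the physical strip and has modulus one on its boundary, so it is bounded by one. It follows that
 \begin{align*}
  |S(\te+3\delta)|\leq\frac{\cosh\te+\sin\frac{2\pi}3}{\cosh\te-\sin\frac{2\pi}3}\cdot\frac{\cosh\te-\sin\pi a}{\cosh\te+\sin\pi a}\leq1\,.
 \end{align*}
 Now \eqref{eq:Centre} and the three lines theorem finish the proof.
\end{proof}

Recall that a {\em symmetric inner function} is a bounded analytic function $\varphi$ on the physical strip with $\varphi(\te+i\pi)=\overline{\varphi(\te)}=\varphi(\te)^{-1}$ for almost all $\te\in\Rl$.

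\begin{definition}
 $\I$ denotes the semigroup of all symmetric inner functions $\varphi$ that satisfy $\varphi(\zeta+2\delta)=\varphi(\zeta)\varphi(\zeta+4\delta)$ for $0<\im\zeta<\frac\pi3$.
\end{definition}

This semigroup is invariant under real shifts of the argument, and it contains $e_x$ for all $x\in\overline W$. The defining equation continues each $\varphi\in\I$ meromorphically across $\Rl$. As $|\varphi|=1$ on $\Rl$, there are neither real zeros nor real poles.

From now on, $S$ is a fixed scattering function with a bound state. The Hilbert space of the model is the usual $S$-symmetric Fock space $\Hil=\bigoplus_{n\geq0}\Hil_n$ \cite{Lec03}. Here $\Hil_0=\Cl\Om$, and $\Hil_n$ consists of all $\Psi_n\in L^2(\Rl^n)$ with
\begin{align}\label{eq:Symmetry}
 \Psi_n(\ldots,\te_k,\te_{k+1},\ldots)=S(\te_{k+1}-\te_k)\,\Psi_n(\ldots,\te_{k+1},\te_k,\ldots)\,.
\end{align}
We denote the particle number operator by $N$, and put $\Hil^\infty:=\bigcap_k\dom N^k$. For a bounded function $\varphi$ on $\Rl$, the operator $\Gamma(\varphi)$ multiplies $\Psi_n$ with $\prod_k\varphi(\te_k)$. Translations, boosts and the spacetime reflection act by $T(x):=\Gamma(e_x)$ and
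\begin{align*}
 (U(t)\Psi)_n(\bte):=\Psi_n(\te_1-t,\ldots,\te_n-t)\,,\qquad
 (J\Psi)_n(\bte):=\overline{\Psi_n(\te_n,\ldots,\te_1)}\,.
\end{align*}
There are two annihilation operators $z,z':\dom N^{1/2}\to L^2(\Rl;\Hil)=\Hil_1\otimes\Hil$,
\begin{align*}
 (z(\te)\Psi)_{n-1}(\bte):=\sqrt n\,\Psi_n(\te,\bte)\,,\qquad
 (z'(\te)\Psi)_{n-1}(\bte):=\sqrt n\,\Psi_n(\bte,\te)\,,
\end{align*}
which are exchanged by $J$. For $\eta\in\Hil_1$ we set $z[\eta]:=\int d\te\,\overline{\eta(\te)}z(\te)$ and $\zd[\eta]:=z[\eta]^*$, and similarly for $z'$. All four operators are bounded by $\|\eta\|(N+1)^{1/2}$. The two creation operators commute with each other, and
\begin{align}\label{eq:Creation}
 (\zpd[\eta]\Psi)_{n}(\te_1,\ldots,\te_n)=\frac1{\sqrt{n}}\sum_{j=1}^n\eta(\te_j)\prod_{k>j}S(\te_k-\te_j)\,\Psi_{n-1}(\te_1,\ldots,\widehat{\te_j},\ldots,\te_n)\,.
\end{align}

It will be convenient to carry along a function $\varphi\in\I$, which behaves like an additional spectator particle. We put $z_\varphi(\te):=\overline{\varphi(\te)}\,z(\te)$, and let $\Sigma(\zeta)$ be the multiplication operator given on $\Hil_n$ by
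\begin{align*}
 \Sigma(\zeta;\bte):=\varphi(\zeta)\prod_{k=1}^nS(\zeta-\te_k)\,.
\end{align*}
This function satisfies the bootstrap equation in $\zeta$. By crossing and Lemma~\ref{Lemma:Contraction},
\begin{align}\label{eq:Sigma}
 \Sigma(\te+k\delta)^*=\Sigma(\te+(6-k)\delta)\,,\qquad\|\Sigma(\zeta)\|\leq1\quad\text{for }0\leq\im\zeta\leq\tfrac\pi6\,.
\end{align}
From \eqref{eq:Symmetry} and \eqref{eq:Creation} one reads off that on $\Hil^\infty$
\begin{align}\label{eq:ZF}
 z'(\te)=\Sigma(\te)z_\varphi(\te)\,,\qquad
 \big[z_\varphi(\te),z'[\eta]\big]=0\,,\qquad
 \big[z_\varphi(\te),\zpd[\eta]\big]=\eta(\te)\,\Sigma(\te)^*\,.
\end{align}

\section{Semibounded fields and their strong commutativity}\label{Section:Commutation}

A single test function and its boosts will be enough for our purposes. For $t\in\Rl$, let
\begin{align*}
 \xi_t(\zeta):=g^{-1}e^{-(\zeta-t-3\delta)^2}\,,\qquad
 w_t(\zeta):=\exp\left(-\tfrac{i}{\pi}(\zeta-t)^3-\tfrac{i\pi}{36}(\zeta-t)\right).
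\end{align*}
The $\xi_t$ are total in $\Hil_1$ and satisfy $\overline{\xi_t(\te+k\delta)}=\xi_t(\te+(6-k)\delta)$. From
\begin{align}\label{eq:wModulus}
 \log|w_t(\te-i\la)|=-\tfrac{3\la}{\pi}(\te-t)^2+\tfrac{\la^3}{\pi}-\tfrac{\pi\la}{36}
\end{align}
we see that $|w_t|=1$ on $\Rl$, that $w_t$ is bounded for $-\frac\pi6\leq\im\zeta\leq0$, and that
\begin{align}\label{eq:wSquare}
 |w_t(\te-\delta)|^2=g\,\xi_t(\te+3\delta)\,.
\end{align}
We introduce the closed operators and the function
\begin{align*}
 a_t:=e^{-\pi D/6}\,w_t\,,\qquad b_t:=e^{\pi D/6}\,\bar w_t\,,\qquad\alpha_t(\te):=\frac{\xi_t(\te+\delta)}{\bar w_t(\te+\delta)}
\end{align*}
on $\Hil_1$. By \eqref{eq:wModulus} we have $\xi_t/\bar w_t\in\Hardy(0,\frac\pi6)$, so that $\alpha_t\in\dom a_t^*$ and $a_t^*\alpha_t=\xi_t$. Now let
\begin{align*}
 A_{t,\varphi}:=(a_t\otimes1)\,z_\varphi\,,\qquad B_t:=(b_t\otimes1)\,z'\,.
\end{align*}
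These operators from $\Hil$ to $L^2(\Rl;\Hil)$ are defined on each $\Hil_n$ on their natural domains, and on $\Hil$ as direct sums. Their shifted versions are
\begin{align*}
 \Ah_{t,\varphi}\Psi:=A_{t,\varphi}\Psi+\alpha_t\otimes\Psi\,,\qquad\Bh_t\Psi:=B_t\Psi+\overline{\alpha_t}\otimes\Psi\,.
\end{align*}
For $\varphi=1$ we drop the index $\varphi$.

\begin{lemma}\label{Lemma:A}
 The operator $A:=A_{t,\varphi}$ is closed and densely defined. For $\eta\in\dom a_t$, the space $\Q:=\{\Psi\in\Hil^\infty:N^k\Psi\in\dom A\text{ for all }k\geq0\}$ is invariant under $z'[\eta]$ and $\zpd[\eta]$, and on $\Q$
 \begin{align}\label{eq:ACommutator}
  \big[\Ah(\te),z'[\eta]\big]=0\,,\qquad\big[\Ah(\te),\zpd[\eta]\big]=(a_t\eta)(\te)\,\Sigma(\te+\delta)^*\,.
 \end{align}
\end{lemma}
\begin{proof}
 On $\Hil_n$, the map $z_\varphi$ is a multiple of an isometry. Hence $A$ is a direct sum of closed operators. By \eqref{eq:Sigma}, the function $\zeta\mapsto\Sigma(\bar\zeta)^*$ is analytic and contractive for $-\frac\pi6<\im\zeta<0$, so multiplication with it preserves $\Hardy(-\frac\pi6,0)$. We may therefore apply $a_t\otimes1$ to the commutators in \eqref{eq:ZF}. This gives \eqref{eq:ACommutator} and the invariance of $\Q$. In particular, $\Q$ contains the total set of vectors $\zpd[\eta_1]\cdots\zpd[\eta_n]\Om$ with $\eta_j\in\dom a_t$.
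\end{proof}

\begin{definition}
 The fields are the semibounded selfadjoint operators
 \begin{align*}
  G_t:=\Ah_t^*\Ah_t-\|\alpha_t\|^2\,,\qquad G_t':=JG_tJ=\Bh_t^*\Bh_t-\|\alpha_t\|^2\,.
 \end{align*}
\end{definition}

We write $G_t[\Phi,\Psi]$ for the form of $G_t$, which has the domain $\dom A_t$. Because of $a_t^*\alpha_t=\xi_t$, we have
\begin{align}\label{eq:Form}
 G_t[\Phi,\Psi]=\langle A_t\Phi,A_t\Psi\rangle+\big\langle\Phi,\big(\zd[\xi_t]+z[\xi_t]\big)\Psi\big\rangle
\end{align}
for $\Phi,\Psi\in\dom A_t$ with $\Psi$ of finite particle number. In particular, $G_t\Om=\xi_t$ and $G'_t\Om=\bar\xi_t$. The second term in \eqref{eq:Form} is the field of \cite{Lec03}. The first term preserves the particle number. By \eqref{eq:wSquare} it is the form of the bound state operator of \cite{CT15}, which acts on one particle as $\psi\mapsto g\,\xi_t(\,\cdot+2\delta)\psi(\,\cdot-2\delta)$. Its positivity, and the factorization by means of a function that is unimodular on $\Rl$, go back to \cite{Tan15,Tan16}.

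Clearly $U(t)G_sU(-t)=G_{s+t}$ and $\Gamma(\varphi)G_s\Gamma(\varphi)^*=\Ah_{s,\varphi}^*\Ah_{s,\varphi}-\|\alpha_s\|^2$. The choice $\varphi=e_x$ describes the translation of $G_s$ into the right wedge.

\begin{theorem}\label{Theorem:Commutation}
 For all $s,t\in\Rl$ and $\varphi\in\I$, the operators $\Gamma(\varphi)G_s\Gamma(\varphi)^*$ and $G_t'$ commute strongly.
\end{theorem}

The proof occupies the next two subsections. In these we fix $s,t,\varphi$, and abbreviate $A:=A_{s,\varphi}$, $B:=B_t$, and
\begin{align*}
 R:=(1+\Ah^*\Ah)^{-1}\,,\qquad L(\te):=(\bar w_s\bar w_t)(\te+\delta)\,\Sigma(\te+\delta)\,.
\end{align*}
Note that $\|R\|\leq1$ and $\|\Ah R\|\leq1$, and that $L$ is a bounded operator on $L^2(\Rl;\Hil)$. Operators on $\Hil$ act on this space pointwise.

\subsection{Resolvents and form domains}

\begin{lemma}\label{Lemma:Resolvent}
 \begin{enumerate}
  \item $R\Hil^\infty\subset\Q$. For $\eta\in\dom a_s$ and $\Psi\in\Hil^\infty$,
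  \begin{align}\label{eq:RCommutator}
   \big[R,z'[\eta]\big]\Psi=R\int d\te\;\overline{(a_s\eta)(\te)}\;\Sigma(\te+\delta)\,(\Ah R\Psi)(\te)\,.
  \end{align}
  In particular, $[R,z'[\eta]]$ and $[R,\zpd[\eta]]$ are bounded in norm by $\|a_s\eta\|$.
  \item $R$ maps $\dom B$ into itself, and on $\dom B$
  \begin{align}\label{eq:BR}
   \Bh R=R\Bh-RL\Ah R\,.
  \end{align}
 \end{enumerate}
\end{lemma}
\begin{proof}
 {\em i)} The operator $R_\tau:=e^{i\tau N}Re^{-i\tau N}$ is the inverse of the operator associated with the form
 \begin{align*}
  q_\tau[\Phi,\Psi]:=\langle\Phi,\Psi\rangle+\langle A\Phi+e^{i\tau}\alpha_s\otimes\Phi,\,A\Psi+e^{i\tau}\alpha_s\otimes\Psi\rangle\,.
 \end{align*}
 These forms are bounded and coercive on the Hilbert space $\dom A$, and they depend smoothly on $\tau$. So $R_\tau:\Hil\to\dom A$ depends smoothly on $\tau$ as well. For $\Psi\in\Hil^\infty$, the function $\tau\mapsto e^{i\tau N}R\Psi=R_\tau e^{i\tau N}\Psi$ is therefore smooth in the graph norm of $A$, which means $R\Psi\in\Q$.

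 Let $\Phi,\Psi\in\Hil^\infty$, and put $\Phi_1:=R\Phi$, $\Psi_1:=R\Psi$. By Lemma~\ref{Lemma:A},
 \begin{align*}
  \langle\Phi,z'[\eta]R\Psi\rangle&=q_0\big[\Phi_1,z'[\eta]\Psi_1\big]=\langle\Phi_1,z'[\eta]\Psi_1\rangle+\langle\Ah\Phi_1,z'[\eta]\Ah\Psi_1\rangle\,,\\
  \langle\Phi,Rz'[\eta]\Psi\rangle&=q_0\big[\zpd[\eta]\Phi_1,\Psi_1\big]=\langle\Phi_1,z'[\eta]\Psi_1\rangle+\langle\Ah\Phi_1,z'[\eta]\Ah\Psi_1\rangle\\
  &\hspace{35mm}+\int d\te\;\overline{(a_s\eta)(\te)}\,\big\langle\Phi_1,\Sigma(\te+\delta)(\Ah\Psi_1)(\te)\big\rangle\,.
 \end{align*}
 The difference of these equations is \eqref{eq:RCommutator}. The norm bound follows from \eqref{eq:Sigma}.

 {\em ii)} Let $\Psi\in\dom B$ have finite particle number, and define $F\in L^2(\Rl;\Hil)$ by $F(\te):=R\,\Sigma(\te+\delta)(\Ah R\Psi)(\te)$. Equation \eqref{eq:RCommutator} says that
 \begin{align*}
  \langle a_s\eta\otimes\Phi,F\rangle=\langle\eta\otimes\Phi,\,Rz'\Psi-z'R\Psi\rangle\,,\qquad\eta\in\dom a_s,\quad\Phi\in\Hil\,.
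 \end{align*}
 Thus $F$ lies in the domain of $a_s^*\otimes1$, and
 \begin{align}\label{eq:zR}
  z'R\Psi=Rz'\Psi-(a_s^*\otimes1)F=Rz'\Psi-\bar w_s\cdot F(\,\cdot-\delta)\,.
 \end{align}
 Here $F(\,\cdot-\delta)\in\Hardy(0,\frac\pi6)$, and $\bar w_s\bar w_t$ is bounded and analytic on this strip. Consequently the last term in \eqref{eq:zR} lies in the domain of $b_t\otimes1$, and is mapped by this operator to $(\bar w_s\bar w_t)(\,\cdot+\delta)F=RL\Ah R\Psi$. Also $Rz'\Psi$ lies in that domain, since $R$ acts on the second tensor factor. Hence $R\Psi\in\dom B$ and $BR\Psi=RB\Psi-RL\Ah R\Psi$. This extends to all of $\dom B$, because $B$ is closed and the vectors of finite particle number form a core. Adding $\overline{\alpha_t}\otimes R\Psi$ on both sides gives \eqref{eq:BR}.
\end{proof}

\subsection{Cancellation of the residues}

So far neither the bootstrap equation nor the value of the residue has been used, except through Lemma~\ref{Lemma:Contraction}. Both enter in the following identity. It is a quadratic form version of the cancellation found in \cite{CT15}, and needs only half as much analytic continuation of the wave functions.

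\begin{proposition}\label{Proposition:Hermitian}
 The form $h(\Phi,\Psi):=\langle\Bh\Phi,L\Ah\Psi\rangle$ on $\dom A\cap\dom B$ is hermitian.
\end{proposition}

In the proof, a contour has to be moved across the poles of $S$. This is possible because $S(0)=-1$ forces the wave functions to vanish at coinciding rapidities. The precise statement is proven in Appendix~\ref{Section:Appendix}.

\begin{lemma}\label{Lemma:Y}
 Let $\Psi\in\Hil_n$ be such that $z_\varphi\Psi\in\Hardy(-\frac\pi6,0)$ and $z'\Psi\in\Hardy(0,\frac\pi6)$. Then there is an $\Hil$-valued function $Y_\Psi\in\Hardy(-\frac\pi6,\frac\pi6)$ with
 \begin{align*}
  Y_\Psi(\zeta)=
  \begin{cases}
   \Sigma(\zeta+2\delta)\,z_\varphi(\zeta)\Psi&-\frac\pi6\leq\im\zeta\leq0\,,\\
   \Sigma(\zeta+4\delta)\,z'(\zeta)\Psi&\phantom{-}0\leq\im\zeta\leq\frac\pi6\,.
  \end{cases}
 \end{align*}
\end{lemma}

\noindent{\em Proof of Proposition~\ref{Proposition:Hermitian}.}
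The form $h$ is continuous for the graph norms of $A$ and $B$. So we may assume that $\Phi$ and $\Psi$ have finite particle number. We may also multiply them with $\Gamma(c_\eps)$, where $c_\eps(\zeta)=e^{-\eps\zeta^4}$. Indeed, $c_\eps$ is bounded on $|\im\zeta|\leq\frac\pi6$ uniformly in $0<\eps\leq1$, so that $\Gamma(c_\eps)\Psi\to\Psi$ in both graph norms as $\eps\to0$. By \eqref{eq:wModulus}, the functions $c_\eps/w_s$ and $c_\eps/\bar w_t$ are bounded on the lower and the upper half of this strip, respectively. After this regularization, Lemma~\ref{Lemma:Y} therefore applies to all components of $\Phi$ and $\Psi$.

By \eqref{eq:wSquare} and the definition of $\alpha_s,\alpha_t$,
\begin{align*}
 \bar w_s(\te+\delta)\,\Ah(\te)&=g\,\xi_s(\te+3\delta)\,z_\varphi(\te-\delta)+\xi_s(\te+\delta)\,,\\
 w_t(\te-\delta)\,\Bh(\te)&=g\,\xi_t(\te+3\delta)\,z'(\te+\delta)+\overline{\xi_t(\te+\delta)}\,.
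\end{align*}
With $u:=\xi_s\xi_t$, this yields $h=h_0+h_1+h_2+h_3$, where
\begin{align*}
 h_0(\Phi,\Psi)&=\int d\te\;u(\te+\delta)\,\langle\Phi,\Sigma(\te+\delta)\Psi\rangle\,,\\
 h_1(\Phi,\Psi)&=g\int d\te\;\xi_s(\te+3\delta)\xi_t(\te+\delta)\,\langle\Phi,Y_\Psi(\te-\delta)\rangle\,,\\
 h_2(\Phi,\Psi)&=g\int d\te\;\xi_s(\te+\delta)\xi_t(\te+3\delta)\,\langle z'(\te+\delta)\Phi,\Sigma(\te+\delta)\Psi\rangle\,,\\
 h_3(\Phi,\Psi)&=g^2\int d\te\;u(\te+3\delta)\,\langle z'(\te+\delta)\Phi,Y_\Psi(\te-\delta)\rangle\,.
\end{align*}
In $h_1$ we shift the contour by $2\delta$, and then use \eqref{eq:Sigma}:
\begin{align*}
 h_1(\Phi,\Psi)=g\int d\te\;\xi_s(\te+5\delta)\xi_t(\te+3\delta)\,\langle\Phi,\Sigma(\te+5\delta)z'(\te+\delta)\Psi\rangle=\overline{h_2(\Psi,\Phi)}\,.
\end{align*}
Thus $h_1+h_2$ is hermitian.

The forms $h_0$ and $h_3$ preserve the particle number, so let $\Phi,\Psi\in\Hil_n$. The function $\zeta\mapsto u(\zeta+4\delta)\langle z'(\bar\zeta)\Phi,Y_\Psi(\zeta)\rangle$ is a product of Hardy functions on $-\frac\pi6<\im\zeta<0$. Hence its integrals over the two boundary lines agree, and
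\begin{align*}
 h_3(\Phi,\Psi)&=g^2\int d\te\;u(\te+4\delta)\,\langle z'(\te)\Phi,\Sigma(\te+4\delta)z'(\te)\Psi\rangle
 =g^2\sum_{k=1}^n\int d^n\bte\;\overline{\Phi(\bte)}\,\Psi(\bte)\,r_k(\bte)\,,\\
 r_k(\bte)&:=(u\varphi)(\te_k+4\delta)\prod_{j\neq k}S(\te_k-\te_j+4\delta)\,.
\end{align*}
We have used that $\overline\Phi\,\Psi$ is a symmetric function. The integrals converge absolutely, because $Y_\Psi$ is square integrable on $\Rl$. On the other hand, $h_0$ is the form of the multiplication by
\begin{align*}
 \mu(\bte):=\int d\te\;u(\te+\delta)\,\Sigma(\te+\delta;\bte)\,.
\end{align*}
The complex conjugate $\overline{\mu}$ is given by the same integral with $\delta$ replaced by $5\delta$, and $\overline{r_k}$ by the formula for $r_k$ with $4\delta$ replaced by $2\delta$. If the $\te_k$ are pairwise distinct, then between the two contours $u\Sigma$ has only the simple poles $\te_k+4\delta$ and $\te_k+2\delta$. By \eqref{eq:Residue}, the residues are $\frac{ig^2}{2\pi}r_k$ and $-\frac{ig^2}{2\pi}\overline{r_k}$. Therefore
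\begin{align*}
 \mu-\overline\mu=-g^2\sum_{k=1}^n(r_k-\overline{r_k})\,.
\end{align*}
So $h_0+h_3$ is the form of the multiplication by the real function $\mu+g^2\sum_kr_k$.\hfill$\square$

\medskip
\noindent{\em Proof of Theorem~\ref{Theorem:Commutation}.}
Let $\Phi,\Psi\in\dom B$. By Lemma~\ref{Lemma:Resolvent}, the vectors $\Phi_1:=R\Phi$ and $\Psi_1:=R\Psi$ lie in $\dom A\cap\dom B$, and
\begin{align*}
 \langle\Bh\Phi,\Bh R\Psi\rangle-\langle\Bh R\Phi,\Bh\Psi\rangle=\langle L\Ah\Phi_1,R\Bh\Psi\rangle-\langle R\Bh\Phi,L\Ah\Psi_1\rangle\,.
\end{align*}
On the right hand side we use \eqref{eq:BR} once more, in the form $R\Bh\Psi=\Bh\Psi_1+RL\Ah\Psi_1$, and likewise for $\Phi$. The two terms $\langle L\Ah\Phi_1,RL\Ah\Psi_1\rangle$ cancel. What remains is $\overline{h(\Psi_1,\Phi_1)}-h(\Phi_1,\Psi_1)$, which vanishes by Proposition~\ref{Proposition:Hermitian}. Hence $G_t'[\Phi,R\Psi]=G_t'[R\Phi,\Psi]$.

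If $\Psi\in\dom G_t'$, the right hand side equals $\langle\Phi,RG_t'\Psi\rangle$. It follows that $R\Psi\in\dom G_t'$ and $G_t'R\Psi=RG_t'\Psi$. As $R$ is a resolvent of $\Gamma(\varphi)G_s\Gamma(\varphi)^*$, this proves the theorem.\hfill$\square$

\section{The wedge algebra and its endomorphisms}\label{Section:Wedge}

Let $\M$ be the von Neumann algebra generated by the resolvents of the operators $\Gamma(\varphi)G_t\Gamma(\varphi)^*$, where $t\in\Rl$ and $\varphi\in\I$. By construction,
\begin{align}\label{eq:Covariance}
 U(t)\M U(-t)=\M\,,\qquad\Gamma(\varphi)\M\Gamma(\varphi)^*\subset\M\,,\qquad t\in\Rl,\quad\varphi\in\I\,.
\end{align}
In particular, $T(x)\M T(-x)\subset\M$ for $x\in\overline W$. The representation $T$ has positive energy, and its invariant vectors are the multiples of $\Om$. The next proposition thus shows that $(\M,T,\Om)$ is a Borchers triple.

\begin{proposition}\label{Proposition:Triple}
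 We have $J\M J\subset\M'$, and $\Om$ is cyclic and separating for $\M$.
\end{proposition}
\begin{proof}
 The algebra $J\M J$ is generated by the resolvents of the operators $\Gamma(\varphi)^*G_t'\Gamma(\varphi)$. As $\I$ is a semigroup, the first claim follows from Theorem~\ref{Theorem:Commutation}. It remains to show that $\Om$ is cyclic for $\M$, for then it is also cyclic for $\M'$.

 Let $E\in\M'$ be the projection onto $\overline{\M\Om}$, and assume $\Hil_k\subset E\Hil$ for $k\leq n$, as is true for $n=0$. Since $E$ commutes with $G_t$, it preserves $\dom A_t$, and $G_t[(1-E)\Phi,\Psi]=0$ for $\Phi\in\dom A_t$ and $\Psi\in\Hil_n\cap\dom A_t$. The vector $(1-E)\Phi$ has no components with $n$ or fewer particles. So \eqref{eq:Form} reduces to $\langle(1-E)\Phi,\zd[\xi_t]\Psi\rangle=0$, which means $\zd[\xi_t]\Psi\in E\Hil$. These vectors are total in $\Hil_{n+1}$, and $E=1$ follows by induction.
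\end{proof}

A similar induction shows that symmetries of $\M$ are determined by their action on one particle.

\begin{lemma}\label{Lemma:Rigidity}
 Let $V_1,V_2$ be unitaries on $\Hil$ with $V_j\Om=\Om$ and $V_j\M V_j^*\subset\M$. If $V_1=V_2$ on $\Hil_1$, then $V_1=V_2$.
\end{lemma}
\begin{proof}
 Assume $V_1=V_2$ on $\Hil_k$ for $k\leq n$, where $n\geq1$. Let $Y\in\M'$. Then $V_j^*YV_j\in\M'$, so that $V_j^*Y\Om\in\dom G_t$ and $G_tV_j^*Y\Om=V_j^*YV_j\xi_t$. For $\Psi\in\Hil_n\cap\dom A_t$, equation \eqref{eq:Form} gives
 \begin{align*}
  \langle YV_j\xi_t,V_j\Psi\rangle=\langle A_tV_j^*Y\Om,A_t\Psi\rangle+\langle Y\Om,V_jz[\xi_t]\Psi\rangle+\langle Y\Om,V_j\zd[\xi_t]\Psi\rangle\,.
 \end{align*}
 The first term on the right involves only the $n$-particle component of $V_j^*Y\Om$, which does not depend on $j$. The left hand side and the second term do not depend on $j$ either. As $\M'\Om$ is dense, $V_1=V_2$ on the vectors $\zd[\xi_t]\Psi$, and hence on $\Hil_{n+1}$.
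\end{proof}

We can now identify the modular data. The use of Borchers' theorem for this purpose follows \cite{BL04}.

\begin{theorem}\label{Theorem:Modular}
 The modular conjugation of $(\M,\Om)$ is $J$, and the modular group is $\Delta^{it}=U(2\pi t)$. In particular, $\M'=J\M J$.
\end{theorem}
\begin{proof}
 Let $J_\Om$ be the modular conjugation. By Borchers' theorem \cite{Bor92}, $\Delta^{it}$ and $J_\Om$ have the same commutation relations with $T$ as $U(2\pi t)$ and $J$. By \eqref{eq:Covariance}, they commute with $U$. So the unitaries $\Delta^{it}U(-2\pi t)$ and $J_\Om J$ commute with $T$ and $U$. They therefore preserve $\Hil_1$, and act there as scalars by irreducibility. On $\Hil_1$ we thus have $\Delta=c\,e^{2\pi D}$ and $J_\Om=c'J$, with $c>0$ and $|c'|=1$.

 As $G_0$ is selfadjoint and affiliated with $\M$, the vector $\xi_0=G_0\Om$ is fixed by $J_\Om\Delta^{1/2}$. It is also fixed by $Je^{\pi D}$, and so $c=c'=1$. Lemma~\ref{Lemma:Rigidity} now implies $\Delta^{it}=U(2\pi t)$. Consequently the subalgebra $J\M J\subset\M'$ is invariant under the modular group. Since it has $\Om$ as a cyclic vector, it equals $\M'$ by Takesaki's theorem \cite{Tak72}. Then $J_\Om J$ normalizes $\M$, and Lemma~\ref{Lemma:Rigidity} gives $J_\Om=J$.
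\end{proof}

\noindent{\em Remark:} The proof of cyclicity used only the operators $G_t$. By Takesaki's theorem, $\M$ is therefore already generated by the boosts of the single operator $G_0$.

\medskip
Let $\E(\M,T)$ denote the semigroup of Longo--Witten endomorphisms, i.e.\ of all unitaries $V$ which commute with $T$ and satisfy $V\Om=\Om$ and $V\M V^*\subset\M$. By Theorem~\ref{Theorem:Modular}, the one-particle part of the standard subspace $\overline{\M_{\rm sa}\Om}$ is $H=\ker(1-Je^{\pi D})$, and $(H,T)$ is the irreducible standard pair of mass $m$. Its endomorphisms are precisely the multiplications by symmetric inner functions \cite{LW11}, \cite[Sect.~3]{LL15}. The bound state selects a subsemigroup.

\begin{theorem}\label{Theorem:Endomorphisms}
 $\E(\M,T)=\{\Gamma(\varphi):\varphi\in\I\}$.
\end{theorem}
\begin{proof}
 One inclusion is \eqref{eq:Covariance}. Conversely, let $V\in\E(\M,T)$. Then $V|_{\Hil_1}$ is an endomorphism of $(H,T)$, and so multiplies with a symmetric inner function $\varphi$. By Lemma~\ref{Lemma:Rigidity}, it suffices to show $\varphi\in\I$.

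 The operator $X:=VG_0V^*$ is affiliated with $\M$, and hence commutes strongly with $G_0'$. Let $\psi:=\xi_t$. The vectors $\psi$ and $G_0'\Om=\bar\xi_0$ lie in the form domain of $X$, because $\bar\varphi$ is bounded and analytic in the lower strip. The vectors $\psi$ and $X\Om=\varphi\xi_0$ lie in the form domain of $G_0'$. The joint spectral theorem therefore gives $X[\psi,G_0'\Om]=G_0'[\psi,X\Om]$. By \eqref{eq:Form} and \eqref{eq:wSquare}, the two sides are
 \begin{align*}
  X[\psi,\bar\xi_0]&=g\int d\te\;\xi_0(\te+3\delta)\,|\varphi(\te+\delta)|^2\,\bar\psi(\te+\delta)\,\xi_0(\te+5\delta)\,,\\
  G_0'[\psi,\varphi\xi_0]&=g\int d\te\;\xi_0(\te+3\delta)\,\bar\psi(\te-\delta)\,(\varphi\xi_0)(\te+\delta)\\
  &=g\int d\te\;\xi_0(\te+5\delta)\,\bar\psi(\te+\delta)\,(\varphi\xi_0)(\te+3\delta)\,.
 \end{align*}
 As $t$ is arbitrary, we obtain $\varphi(\te+3\delta)=|\varphi(\te+\delta)|^2=\varphi(\te+\delta)\varphi(\te+5\delta)$ for $\te\in\Rl$. By analytic continuation, this is the bootstrap equation.
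\end{proof}

\section{Cyclicity of local algebras and collision states}\label{Section:Local}

We write $\M_x:=T(x)\M T(-x)$. To the double cone $O_{x,y}=(W+x)\cap(-W+y)$, where $y-x\in W$, we assign the algebra
\begin{align*}
 \A(O_{x,y}):=\M_x\cap\M_y'\,.
\end{align*}
As for any Borchers triple, this defines an isotonous and local net \cite{Bor92}. By Theorem~\ref{Theorem:Modular}, it is covariant under $T$, $U$ and $J$. Let $O_r$ be the double cone over the interval $(-r,r)$ of the line $x_0=0$.

\begin{theorem}\label{Theorem:Main}
 Let $S$ be a regular scattering function with a bound state.
 \begin{enumerate}
  \item There is $r_S<\infty$ such that for all $r>r_S$, the algebra $\A(O_r)$ is a factor of type {\rm III}$_1$ and has $\Om$ as a cyclic and separating vector.
  \item The net $\A$ is asymptotically complete. Its scattering operator preserves the particle number, and acts on $n$-particle wave functions by multiplication with
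  \begin{align*}
   \prod_{1\leq j<k\leq n}S(|\te_j-\te_k|)\,.
  \end{align*}
 \end{enumerate}
\end{theorem}

The two parts are proven in the following two subsections.

\subsection{Modular nuclearity}

We follow the strategy of \cite{BL04,Lec08,AL17}, which combines analyticity of wave functions with the Pauli principle. The analyticity was obtained there from iterated commutators with the fields, which are not available here. It turns out that a single estimate in the form domain of $G_0'$ is enough.

Let $x_s$ denote the spatial translation by $s>0$, so that $|e_{x_s}(\te+i\la)|=e^{-ms\cosh\te\sin\la}$.

\begin{proposition}\label{Proposition:Nuclearity}
 Let $S$ be regular. For sufficiently large $s$, the map $\M\to\Hil$, $X\mapsto\Delta^{1/4}T(x_s)X\Om$, is nuclear.
\end{proposition}
\begin{proof}
 Let $X\in\M$ with $\|X\|\leq1$, and let $n\geq1$. The constants below are independent of $X$, $n$ and $s$.

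 Since $X$ commutes with $\Bh_0^*\Bh_0$, we have $X\Om\in\dom B_0$ and $\|\Bh_0X\Om\|\leq\|\Bh_0\Om\|=\|\alpha_0\|$. Thus $\bar w_0(\te_n)\,(X\Om)_n(\bte)$, regarded as a function of $\te_n$ with values in $L^2(\Rl^{n-1})$, lies in $\Hardy(0,\frac\pi6)$, with uniformly bounded norm. By \eqref{eq:wModulus}, the function $e_{x_1}/\bar w_0$ is bounded on this strip. Hence also
 \begin{align*}
  \Psi_n:=(T(x_1)X\Om)_n
 \end{align*}
 has uniformly bounded norm in $\Hardy(0,\frac\pi6)$ as a function of its last variable. Because of $\Delta^{1/2}\Psi_n=(JT(x_1)X^*\Om)_n$, the vector $\Delta^{1/2}\Psi_n$ has uniformly bounded norm in $\Hardy(-\frac\pi6,0)$ as a function of its first variable.

 By regularity, there is $0<\kappa\leq\frac\pi6$ such that $S$ and $1/S=S(-\,\cdot\,)$ are bounded for $|\im\zeta|\leq\kappa$. On this strip, let $\rho$ be the analytic square root of $-S$ with $\rho(0)=1$. It is bounded, has modulus one on $\Rl$, and satisfies $\rho(-\zeta)=\rho(\zeta)^{-1}$. The multiplication $\Theta_n$ by $\prod_{j<k}\rho(\te_j-\te_k)$ therefore maps $\Hil_n$ unitarily onto the totally antisymmetric functions.

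 Let $D_j:=i\,\partial/\partial\te_j$. We regard $\Delta^{1/2}=e^{\pi(D_1+\ldots+D_n)}$ as an operator on $L^2(\Rl^n)$, where it commutes with $\Theta_n$. Each variable occurs in $n-1$ factors of $\Theta_n$. For $\Phi:=\Theta_n\Psi_n$ we thus find
 \begin{align*}
  \|e^{\kappa D_j}\Phi\|\leq C^n\,,\qquad\|e^{-\kappa D_j}\Delta^{1/2}\Phi\|\leq C^n\,,
 \end{align*}
 first for $j=n$ and $j=1$, respectively, and then for all $j$ by antisymmetry. Moreover, $\|\Phi\|\leq1$ and $\|\Delta^{1/2}\Phi\|\leq1$. The Cauchy--Schwarz inequality in the joint spectral representation of the $D_j$ gives $\|e^{\pm\kappa D_j/2}\Delta^{1/4}\Phi\|\leq C^n$, where we take $C\geq1$. By the inequality between the geometric and the arithmetic mean,
 \begin{align}\label{eq:AMGM}
  \Big\|\prod_{j=1}^ne^{\kappa|D_j|/2n}\,\Delta^{1/4}\Phi\Big\|\leq\frac1n\sum_{j=1}^n\big\|e^{\kappa|D_j|/2}\Delta^{1/4}\Phi\big\|\leq2C^n\,.
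 \end{align}

 Now let $s\geq1$. On $\Hil_n$ we have $\Delta^{1/4}T(x_s)\supset\prod_je^{-ms\cosh\te_j}\,\Delta^{1/4}$. Hence the map $X\mapsto\Theta_n(\Delta^{1/4}T(x_{s+1})X\Om)_n$ is the composition of a linear map of norm at most $2C^n$, given by \eqref{eq:AMGM}, with the $n$-th antisymmetric tensor power of
 \begin{align*}
  K_n:=e^{-ms\cosh\te}\,e^{-\kappa|D|/2n}\,.
 \end{align*}
 By the Birman--Solomyak theorem \cite[Thm.~4.5]{Sim05}, the trace norm of an operator $f(\te)f'(D)$ is at most a constant times the product of $\sum_{k\in\mathbb Z}\|f\|_{L^2(k,k+1)}$ and the same expression for $f'$. This gives $\|K_n\|_1\leq C'ne^{-ms}$. The antisymmetric tensor power has trace norm at most $\|K_n\|_1^n/n!$. The nuclear norm of our map, for the translation $x_{s+1}$, is therefore bounded by
 \begin{align*}
  1+2\sum_{n=1}^\infty\big(CC'e^{-ms}\big)^n\,\frac{n^n}{n!}\,,
 \end{align*}
 which is finite for large $s$.
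\end{proof}

Since the vacuum is unique, $\M$ is a factor of type III$_1$ \cite{Lon79}. For factors, the nuclearity in Proposition~\ref{Proposition:Nuclearity} implies that the inclusion $\M_{x_s}\subset\M$ is split, i.e.\ has an intermediate type I factor \cite{BDL90,BL04}. The consequences of this property are known from \cite{BL04,Lec08}. As we have it only for large $s$, we include a proof in Appendix~\ref{Section:Appendix}.

\begin{lemma}\label{Lemma:Split}
 Let $\M_x\subset\M$ be split for some $x\in W$. Then $\A(O_{0,x})$ is a factor of type {\rm III}$_1$, and $\Om$ is cyclic for $\A(O)$ whenever $O\supset\overline{O_{0,x}}$.
\end{lemma}

Together with translation covariance and Proposition~\ref{Proposition:Triple}, this proves Theorem~\ref{Theorem:Main}~$i)$.

\subsection{Collision states}

The mass spectrum of $T$ is $\{0,m\}\cup[2m,\infty)$, so Haag--Ruelle theory applies to $\A$. We recall what is needed from \cite{Araki} and \cite[Sect.~3]{BBS01}. Let $X\in\B(\Hil)$ be such that $(X\Om)_1$ is a real analytic function, and let $\psi\in C_c^\infty(\Rl)$ have a support on which this function has no zeros. Let $\mathcal V$ be a neighbourhood of $\{(1,-\tanh\te):\te\in\supp\psi\}$ in the $(x_0,x_1)$-plane. Then there are Schwartz functions $f_\tau$, $\tau\in\Rl$, such that the operators
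\begin{align*}
 X_\tau(\psi):=\int d^2x\,f_\tau(x)\,T(x)XT(-x)
\end{align*}
satisfy $X_\tau(\psi)\Om=\psi$ and have energy-momentum transfer in a fixed compact set. The $L^1$-norm of $f_\tau$ grows at most polynomially, and its part outside $\tau\mathcal V$ is $O(|\tau|^{-\infty})$. If $X$ is local and the $\psi_j$ have disjoint supports, then the limits of $X_\tau(\psi_1)\cdots X_\tau(\psi_n)\Om$ for $\tau\to\pm\infty$ are the outgoing and incoming collision states. They depend only on $\psi_1,\ldots,\psi_n$, and do so continuously.

In \cite[Sect.~6]{Lec08}, the collision states are computed with the help of the fields. Our fields have no translation invariant domain at hand, and we use instead the resolvent $R:=(G_0+c)^{-1}$, where $c:=1+\|\alpha_0\|^2$. By Lemma~\ref{Lemma:Resolvent}, $R\Om\in\dom A_0\cap\dom B_0$. So $(R\Om)_1$ continues analytically to both sides of $\Rl$, and is real analytic. It is not zero, because $\langle\xi_0,R\Om\rangle=1-c\langle\Om,R\Om\rangle<0$ by Jensen's inequality and $\langle\Om,G_0\Om\rangle=0$, $G_0\Om\neq0$.

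\begin{lemma}\label{Lemma:Asymptotics}
 Let $\psi,\eta\in C_c^\infty(\Rl)$, with $\supp\psi$ free of zeros of $(R\Om)_1$, and let $\Psi$ have bounded energy. If $\supp\psi<\supp\eta$ and $\mathcal V$ is small enough, then
 \begin{align*}
  \big\|\big[R_\tau(\psi),\zpd[\eta]\big]\Psi\big\|=O(|\tau|^{-\infty})\qquad\text{as }\tau\to+\infty\,.
 \end{align*}
 If $\supp\psi>\supp\eta$, the same holds as $\tau\to-\infty$.
\end{lemma}
\begin{proof}
 In both cases there is $v>0$ such that $m(x_0\sinh\te+x_1\cosh\te)\geq2v|\tau|$ for all $x\in\tau\mathcal V$ and $\te\in\supp\eta$. For such $x$ we decompose $e_{-x}\eta=\eta_1+\eta_2$, where $w_0\eta_1$ and $w_0\eta_2$ are the spectral components of $w_0e_{-x}\eta$ with $D>v|\tau|$ and $D\leq v|\tau|$, respectively. Then
 \begin{align*}
  \|a_0\eta_1\|\leq e^{-\pi v|\tau|/6}\,\|\eta\|\,.
 \end{align*}
 The Fourier component of $w_0e_{-x}\eta$ at $D=k$ is an integral with phase $k\te-m(x_0\cosh\te+x_1\sinh\te)$. For $k\leq v|\tau|$, the derivative of this phase is comparable to $|k|+|\tau|$ in modulus, and all higher derivatives are $O(|\tau|)$. Integration by parts gives $\|\eta_2\|=O(|\tau|^{-\infty})$, uniformly in $x\in\tau\mathcal V$.

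 The vector to be estimated has energy bounded independently of $\tau$. So it is unchanged by the projection $E$ onto the states with at most $n$ particles, for some fixed $n$ with $E\Psi=\Psi$. By Lemma~\ref{Lemma:Resolvent}~$i)$,
 \begin{align*}
  \big\|E\big[T(x)RT(-x),\zpd[\eta]\big]E\big\|=\big\|E\big[R,\zpd[e_{-x}\eta]\big]E\big\|\leq\|a_0\eta_1\|+2\sqrt{n+1}\,\|\eta_2\|
 \end{align*}
 for $x\in\tau\mathcal V$. For all other $x$, the left hand side is at most $2\sqrt{n+1}\,\|\eta\|$. Integrating against $f_\tau$ proves the claim.
\end{proof}

\noindent{\em Proof of Theorem~\ref{Theorem:Main}~$ii)$.}
By part $i)$, there is a local operator $X$ with $(X\Om)_1\neq0$. This function is real analytic, since $X$ is localized in a right and in a left wedge. Let $\psi_1,\ldots,\psi_n\in C_c^\infty(\Rl)$ have supports that avoid the isolated zeros of $(X\Om)_1$ and $(R\Om)_1$, and assume $\supp\psi_1<\ldots<\supp\psi_n$. We write $\approx$ for equality up to $O(\tau^{-\infty})$ as $\tau\to+\infty$, and claim that
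\begin{align}\label{eq:Out}
 X_\tau(\psi_1)\cdots X_\tau(\psi_n)\Om\approx\zd[\psi_1]\cdots\zd[\psi_n]\Om\,.
\end{align}
This is clear for $n=1$. For the induction step, let
\begin{align*}
 \Psi:=\zd[\psi_2]\cdots\zd[\psi_n]\Om=\zpd[\psi_n]\cdots\zpd[\psi_2]\Om\,.
\end{align*}
The particle $\psi_1$ moves to the right of all others. So for $j\geq2$, the commutators of $X_\tau(\psi_j)$ with $X_\tau(\psi_1)$ and with $R_\tau(\psi_1)$ are $O(\tau^{-\infty})$ in norm, by locality and because $R\in\M$. Using $X_\tau(\psi_1)\Om=R_\tau(\psi_1)\Om$, the induction hypothesis, and finally Lemma~\ref{Lemma:Asymptotics}, we obtain
\begin{align*}
 X_\tau(\psi_1)\cdots X_\tau(\psi_n)\Om&\approx X_\tau(\psi_2)\cdots X_\tau(\psi_n)R_\tau(\psi_1)\Om\approx R_\tau(\psi_1)\Psi\\
 &\approx\zpd[\psi_n]\cdots\zpd[\psi_2]\psi_1=\zd[\psi_1]\Psi\,.
\end{align*}
This proves \eqref{eq:Out}. For $\tau\to-\infty$ the particle $\psi_n$ is the rightmost one, and the same argument shows that the incoming state is $\zd[\psi_n]\cdots\zd[\psi_1]\Om$.

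On the region $\te_1<\ldots<\te_n$, the outgoing state has the wave function $n!^{-1/2}\prod_j\psi_j(\te_j)$. By \eqref{eq:Symmetry}, the incoming state has the same wave function multiplied by $\prod_{j<k}S(\te_k-\te_j)$. Both families are total in $\Hil_n$, and the theorem follows.\hfill$\square$

\section{Discussion and Conclusions}\label{Section:Conclusions}

With a single species of particles, the only possible bound state is the particle itself. Theorem~\ref{Theorem:Main} thus extends the operator-algebraic solution of the inverse scattering problem \cite{Lec08,AL17} to the case of one species that had been left out. The Hilbert space, the representation of the Poincar\'e group and the modular data are given by the same formulas as in the absence of poles. In particular, the one-particle standard subspace does not see the bound state. What changes is the algebra $\M$: by \eqref{eq:Form}, the fields have non-vanishing matrix elements between one-particle states, proportional to the coupling $g$.

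This difference shows clearly in the endomorphisms. Every symmetric inner function $\varphi$ is an endomorphism of the one-particle standard pair, and gives one of the nets of standard subspaces studied in \cite{LL15}. By Theorem~\ref{Theorem:Endomorphisms}, it lifts to $\M$ exactly if it solves the bootstrap equation. On the other hand, the quotient $S/s_{2/3}$ belongs to $\I$ for every scattering function with a bound state. So the same semigroup describes the endomorphisms of one of these models and contains the factors by which the S-matrices of the different models arise from $s_{2/3}$. The proof of Theorem~\ref{Theorem:Commutation} explains this, since $\varphi$ and $S$ enter it only through the product $\Sigma$. This gives a concrete instance of the relation between endomorphisms and scattering functions that was asked for in \cite{LL15}.

Three questions are not answered here. First, we have shown that the minimal localization radius is finite, but not that it vanishes for the Bullough--Dodd S-matrix. Our estimate continues only one rapidity at a time, and a proof for small double cones would presumably need simultaneous continuation in many of them. Second, the net is characterized by its S-matrix, and we do not relate it to a Lagrangian. Third, in models with several species, such as the $Z(N)$ and affine Toda models of \cite{CT17}, the bound state operators change the species and are in general not semibounded. These models would need a substitute for the square \eqref{eq:Intro}.

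\appendix
\section{Appendix}\label{Section:Appendix}

This appendix contains the proofs of Lemma~\ref{Lemma:Y} and Lemma~\ref{Lemma:Split}.

\subsection{Continuation across the poles}

\noindent{\em Proof of Lemma~\ref{Lemma:Y}.}
We may assume $n\geq1$. For almost all $\bte=(\te_2,\ldots,\te_n)$, the entries $\te_k$ are pairwise distinct, and the scalar functions
\begin{align*}
 \psi_-(\te):=\overline{\varphi(\te)}\,\Psi(\te,\bte)\,,\qquad\psi_+(\te):=\Psi(\bte,\te)
\end{align*}
lie in $\Hardy(-\frac\pi6,0)$ and $\Hardy(0,\frac\pi6)$, respectively. By \eqref{eq:ZF}, they satisfy $\psi_+=\Sigma(\,\cdot\,;\bte)\psi_-$ on $\Rl$. The function $\Sigma(\,\cdot\,;\bte)$ is analytic and free of zeros near each compact real interval, locally uniformly in $\bte$. So $\psi_+/\Sigma$ continues $\psi_-$ analytically across $\Rl$, and Cauchy's estimates give $\partial_1\Psi\in L^2_{\rm loc}(\Rl^n)$. By \eqref{eq:Symmetry}, the same holds for all first derivatives of $\Psi$.

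Hence $\Psi$ has a trace on the hyperplane $\te_1=\te_2$, and \eqref{eq:Symmetry} holds for this trace. As $S(0)=-1$, the trace vanishes. Permuting $\te_2,\ldots,\te_n$, we get the same for all hyperplanes $\te_1=\te_k$. These traces can be computed from the continuous representatives of $\Psi$ on the lines parallel to the first axis. Therefore $\psi_-(\te_k)=0$ for $k=2,\ldots,n$ and almost all $\bte$.

By the bootstrap equation, the two expressions
\begin{align*}
 y(\zeta):=\Sigma(\zeta+2\delta;\bte)\,\psi_-(\zeta)=\Sigma(\zeta+4\delta;\bte)\,\psi_+(\zeta)
\end{align*}
agree near $\Rl$. We use the first one in the lower and the second one in the upper half of the strip $|\im\zeta|<\frac\pi6$. The only possible poles are simple ones at the points $\te_k$, and they are cancelled by the zeros of $\psi_-$. So $y$ is analytic in the strip. Outside small discs around the $\te_k$, it is bounded by a multiple of $|\psi_-|$ or $|\psi_+|$, respectively. Hence $y\in\Hardy(-\frac\pi6,\frac\pi6)$.

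On the two boundary lines, the factors $\Sigma(\te+\delta;\bte)$ and $\Sigma(\te+5\delta;\bte)$ have modulus at most one by \eqref{eq:Sigma}. The three lines theorem now gives
\begin{align*}
 \|y(\,\cdot+i\la)\|^2\leq\|\psi_-(\,\cdot-\delta)\|^2+\|\psi_+(\,\cdot+\delta)\|^2\,,\qquad|\la|\leq\tfrac\pi6\,.
\end{align*}
The right hand side is integrable over $\bte$. Thus $Y_\Psi:=\sqrt n\,y$ is a vector-valued Hardy function, as claimed.\hfill$\square$

\subsection{Split inclusions and the Reeh--Schlieder property}

\noindent{\em Proof of Lemma~\ref{Lemma:Split}.}
The intermediate type I factor gives a factorization $\Hil=\K_1\otimes\K_2$ in which $\M_x=\NN_1\otimes1$ and $\M=\B(\K_1)\otimes\NN_2$. Here $\NN_1$ and $\NN_2$ are factors of type III$_1$, and so is $\C:=\A(O_{0,x})=\NN_1'\otimes\NN_2$. We also read off
\begin{align}\label{eq:Normal}
 \C'=\NN_1\otimes\NN_2'\,,\qquad\C'\cap\M=\M_x\,,\qquad\C'\cap\M_x'=\M'=1\otimes\NN_2'\,.
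\end{align}
Let $\C_y:=T(y)\C T(-y)$, and consider the algebras
\begin{align*}
 \R_+:=\bigvee_{k\geq1}\C_{kx}\subset\M_x\,,\qquad\R_-:=\bigvee_{k\leq-1}\C_{kx}\subset\M'\,.
\end{align*}
Applying the translates of \eqref{eq:Normal} repeatedly, we find $\R_+'\cap\M_x\subset\bigcap_k\M_{kx}=\bigcap_y\M_y$.

The last algebra is trivial. Indeed, if $X$ belongs to it and $Y\in\M'$, then $\langle Y^*\Om,T(y)X\Om\rangle=\langle X^*\Om,T(-y)Y\Om\rangle$ for all $y\in\Rl^2$. By the spectrum condition this function is constant, so $X\Om\in\Cl\Om$ and $X\in\Cl1$. In the same way, $\R_-'\cap\M'=\Cl1$.

An operator that commutes with all $\C_y$ lies in $\NN_1\otimes\NN_2'$ and commutes with $\R_+$ and $\R_-$. By the commutation theorem for tensor products, it lies in the tensor product of the two relative commutants just computed, and hence is a scalar. Thus the translates of $\C$ generate $\B(\Hil)$.

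Finally, let $O\supset\overline{O_{0,x}}$ and $\Psi\perp\A(O)\Om$. For $X_1,\ldots,X_k\in\C$, the function
\begin{align*}
 (y_1,\ldots,y_k)\longmapsto\langle\Psi,T(y_1)X_1T(y_2)X_2\cdots T(y_k)X_k\Om\rangle
\end{align*}
vanishes near the origin. By the spectrum condition it is the boundary value of an analytic function, so it vanishes identically. Hence $\Psi\perp\B(\Hil)\Om$, that is, $\Psi=0$.\hfill$\square$

\end{document}
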